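\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{assu}[thm]{Assumption}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\En}{\mathcal{E}}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{The quenched invariance principle for nonreversible Markov chains
under a sharp square condition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider sums $S_n=\sum_{t<n}f(X_t)$ along an ergodic Markov chain
started at a fixed point. Neither irreducibility, nor reversibility, nor a
sector condition is assumed. We show that if $f\in H_{-1}$ and
\[
\sum_{n\ge1}n^{-2}\,\|\E(S_n\mid X_0)\|_2^2<\infty,
\]
then from almost every starting point the maximum of $|S_t|$ over $t\le n$ is
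of order $\sqrt n$ in probability, with a bound that depends only on
$\|f\|_{-1}$. If moreover $f$ is an $H_{-1}$-limit of coboundaries of the chain
or of its time reversal, the invariance principle holds from almost every
starting point. This covers all $H_{-1}$ functions of chains with a normal
transition operator, and all reversed martingale differences that satisfy the
displayed condition. An example with independent Gaussian summands shows that
the condition cannot be replaced by any slower regular rate.
\end{abstract}

\noindent\emph{AMS subject classifications:} 60F17, 60J05; 60G42.\\
\emph{Keywords:} quenched invariance principle, nonreversible Markov chain,
normal operator, $H_{-1}$ condition, drift inequality, reversed martingale.

\section{Introduction}

Let $(X_t)$ be a Markov chain with kernel $P$ and ergodic invariant
distribution $\pi$. Many questions about Monte Carlo error and about motion in
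random media concern the fluctuations of
\[
S_n=\sum_{t=0}^{n-1}f(X_t),
\]
where $f$ is centred and square integrable. Limit theorems for $S_n$ are most
easily proved for $X_0\sim\pi$. In applications, however, the chain starts from
a given state. A limit theorem that holds from $\pi$-almost every starting
point is called \emph{quenched}. For Harris chains the two versions are
equivalent. Without irreducibility they are not, see e.g.\ \cite{VW}.

The standard tool in the stationary setting is approximation by a martingale.
Gordin and Lifshitz \cite{GL} treated coboundaries $f=(I-P)g$. Kipnis and
Varadhan \cite{KV} proved the invariance principle for reversible chains and
all $f\in H_{-1}$, and asked whether it is quenched. Their method was extended
to nonreversible processes in \cite{Toth,HTV}, see the monograph \cite{KLO}.
For discrete time chains, in particular those with $PP^*=P^*P$, the space
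$H_{-1}$ was studied by Cuny and Lin \cite{CL}. The quenched problem for normal
and reversible chains is surveyed in \cite{PelS}.

The goal of this paper is to determine how fast the conditional means
$V_nf=\sum_{t<n}P^tf$ may grow if the nonreversible $H_{-1}$ theory is to hold
in quenched form. We show that the answer is the square condition
\begin{equation}\label{square}
\sum_{n\ge1}\frac{\|V_nf\|^2}{n^2}<\infty .
\end{equation}

Earlier quenched criteria in terms of $\|V_nf\|$ ask for more. For normal
operators, Derriennic and Lin \cite{DL} needed a polynomial strengthening of
(\ref{square}) and Cuny \cite{Cuny} a logarithmic one. For reversible chains
see also \cite{CP}. The best general result is due to Cuny and Merlev\`ede
\cite{CM}, who proved the quenched invariance principle under the condition of
Maxwell and Woodroofe \cite{MW},
\begin{equation}\label{MW}
\sum_{n\ge1}\frac{\|V_nf\|}{n^{3/2}}<\infty .
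\end{equation}
Criteria of other types are given in \cite{DMP,BPP,PelQ}. If
$\|V_nf\|\asymp\sqrt n/\log^\beta n$, then (\ref{MW}) requires $\beta>1$ and
(\ref{square}) requires $\beta>1/2$. By itself (\ref{square}) is too weak. It
does not give the quenched central limit theorem for normal operators
\cite{DL}, and in general it does not even give the stationary one \cite{Vol}.

Our approach is to bound the mean square of a stopped resolvent martingale
directly under the law of the chain started at $x$. In Section~\ref{sec:prel}
we dominate the resolvents at all scales by one function that satisfies a drift
inequality, and we show that such a function is $o(\sqrt t)$ along the
trajectory. In Section~\ref{sec:max} this allows us to integrate by parts along
the trajectory, which yields the maximal bound of Theorem~\ref{thm:max}. The
invariance principle is derived in Section~\ref{sec:ip}.
Section~\ref{sec:ex} contains the example which shows that (\ref{square}) is
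sharp.

\subsection{Notation and Basic Definitions}

The state space is standard Borel. We write $\Pb$, $\E$ for the stationary chain
$(X_t)_{t\in\mathbb Z}$ and $\Pb_x$, $\E_x$ for the chain started at $x$.
The norm and inner product of $L^2=L^2(\pi)$ are $\|\cdot\|$ and
$\langle\cdot,\cdot\rangle$, and $P^*$ is the adjoint of $P$. The letter $C$
denotes absolute constants. Put
\[
\Delta_sg=g(X_{s+1})-g(X_s),\qquad
\En(g)=\langle g,(I-P)g\rangle=\tfrac12\E(\Delta_0g)^2 .
\]
For $f\in L^2$, let $\|f\|_{-1}$ be the least $c\le\infty$ such that
$|\langle f,g\rangle|\le c\,\En(g)^{1/2}$ for all $g\in L^2$, and let
$H_{-1}=\{f\in L^2:\|f\|_{-1}<\infty\}$. Taking $g=f$ gives
$\|f\|\le\sqrt2\|f\|_{-1}$. By Jensen's inequality, $\|(I-Q)g\|^2\le2\En(g)$
for $Q=P$ and for $Q=P^*$. Hence $H_{-1}$ contains both $(I-P)L^2$ and
$(I-P^*)L^2$.

A \emph{flow} is a function $G(y,z)$ with
$\|G\|^2:=\E G(X_0,X_1)^2<\infty$. We write $G_s=G(X_s,X_{s+1})$ and define
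\begin{align*}
\dv G(X_0)&=\E(G_0\mid X_0)-\E(G_{-1}\mid X_0),\\
\Lambda(g,G)(y)&=\E_y(G_0\,\Delta_0g).
\end{align*}
For a bounded function $a$, let $G^a(y,z)=a(z)G(y,z)$. The definitions give the
product rule
\begin{equation}\label{product}
a\dv G+\Lambda(a,G)=\dv G^a .
\end{equation}

A property of $(X_t)_{t\ge0}$ that holds $\Pb$-a.s.\ also holds $\Pb_x$-a.s.\
for $\pi$-a.e.\ $x$. Hopf's ergodic theorem \cite{Kr} states that
$n^{-1}\sum_{s<n}P^sg\to\pi(g)$ a.e.\ for $g\in L^1(\pi)$. Thus for every flow
$G$ and a.e.\ $x$,
\begin{equation}\label{hopf}
\frac1n\E_x\sum_{s<n}G_s^2\to\|G\|^2,\qquad
\frac1n\E_x\max_{s<n}G_s^2\to0 .
\end{equation}
For the second limit, use
$\max_sG_s^2\le L^2+\sum_sG_s^2\mathbf1\{|G_s|>L\}$ and let $L\to\infty$.

\section{Assumptions and Preliminary Lemmas}\label{sec:prel}

We work with the following conditions on $f$.

\begin{assu}\label{ass}~
\begin{itemize}
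\item[(A.1)] Finite energy. $f\in H_{-1}$.
\item[(A.2)] Square condition. The series (\ref{square}) converges.
\item[(A.3)] Approximation. For $Q=P$ or for $Q=P^*$ there are $g_k\in L^2$
such that $\|f-(I-Q)g_k\|_{-1}\to0$.
\end{itemize}
\end{assu}

Condition (A.3) with $Q=P$ is the usual route to the stationary invariance
principle in the nonreversible theory, cf.\ \cite{KLO,HTV}. It will not be
needed before Section~\ref{sec:ip}.

The first lemma is the forward--backward martingale decomposition
\cite{LZ,Wu,CL} in a form that suits us.

\begin{lemma}\label{lem:flow}
Every $f\in H_{-1}$ can be written as $f=\dv F$ with
$\|F\|^2\le\frac12\|f\|_{-1}^2$. For every flow $G$,
\begin{equation}\label{fb}
\E\max_{m\le n}\Big(\sum_{s<m}\dv G(X_s)\Big)^2\le Cn\|G\|^2 .
\end{equation}
\end{lemma}

\begin{proof}
We have $\langle\dv F,g\rangle=-\E(F_0\Delta_0g)$. The linear functional
$-\Delta_0g\mapsto\langle f,g\rangle$ is well defined and has norm at most
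$\|f\|_{-1}/\sqrt2$, so the Riesz theorem provides $F$. Next,
\[
\dv G(X_s)=\big[\E(G_s|X_s)-G_s\big]+\big[G_{s-1}-\E(G_{s-1}|X_s)\big]
+\big[G_s-G_{s-1}\big].
\]
By the Markov property, the first terms are martingale differences and the
second terms are martingale differences in reversed time. Apply Doob's
inequality to both. The third terms telescope, and
$\E\max_{-1\le s<n}G_s^2\le(n+1)\|G\|^2$.
\end{proof}

The next lemma is the main tool. Its proof uses dyadic truncations of a function
of finite energy, a device familiar from Maz'ya's capacitary inequalities
\cite{Maz}. Without reversibility, finite energy does not control how fast a
function can rise along the trajectory. The drift inequality controls how fast
it can fall, and this will be enough.

\begin{lemma}\label{lem:drift}
Let $f\in H_{-1}$. Let $\Phi_J\in L^2$ be nonnegative functions that increase to
an a.e.\ finite function $\Phi$, and assume that
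\begin{equation}\label{drift}
\Phi_J\le f+P\Phi_J\qquad\text{on }\{\Phi_J>0\}.
\end{equation}
Then $\E(\Delta_0\Phi)^2\le2\|f\|_{-1}^2$ and $\Phi(X_t)=o(\sqrt t)$ a.s.
\end{lemma}

\begin{proof}
Multiplying (\ref{drift}) by $\Phi_J$ gives
$\En(\Phi_J)\le\langle f,\Phi_J\rangle$, and hence
$\En(\Phi_J)\le\|f\|_{-1}^2$. The first claim follows from Fatou's lemma. In
particular $P\Phi<\infty$ a.e., and (\ref{drift}) holds for $\Phi$ by monotone
convergence.

Fix a nondecreasing $C^2$ function $\psi$ with $\psi=0$ on $(-\infty,1]$ and
$\psi=1$ on $[2,\infty)$. For $\eta>0$ put $h_k=\eta2^{k/2}$ and
$\psi_k(y)=\psi(y/h_k)$. Let $y,z\ge0$ and $d=|z-y|$. Then
\begin{equation}\label{elem}
\begin{gathered}
\sum_kh_k^2\,\psi_k'(y)^2\le C,\qquad
\sum_kh_k^2\,|\psi_k'(z)-\psi_k'(y)|\le Cd,\\
\sum_kh_k^2\Big\{(\psi_k(z)-\psi_k(y))^2
+|\psi_k(z)-\psi_k(y)-\psi_k'(y)(z-y)|\Big\}\le Cd^2 .
\end{gathered}
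\end{equation}
Indeed, the first sum has at most three nonzero terms, each of them bounded. In
the other two sums, the terms with $h_k\le d$ are at most $Ch_k$ and $Ch_kd$
respectively, and these bounds form geometric series. A term with $h_k>d$
vanishes unless $h_k\le\max(y,z)\le3h_k$. There are at most four such terms, and
Taylor's formula bounds them by $Cd$ and $Cd^2$ respectively.

Let $a_k=\psi_k(\Phi)$, $b_k=\psi_k'(\Phi)$ and $f=\dv F$. Define
\[
q_k(y)=\E_y\big|\Delta_0a_k-b_k(y)\Delta_0\Phi\big|+\E_y|F_0\Delta_0b_k| .
\]
The function $b_k$ is nonnegative and vanishes on $\{\Phi=0\}$, so
$b_k(\Phi-P\Phi)\le b_kf$. Together with (\ref{product}) this gives
\begin{equation}\label{ak}
a_k-Pa_k\le\dv F^{b_k}+q_k .
\end{equation}
By (\ref{elem}) and the first claim,
\begin{equation}\label{summable}
\sum_k2^k\Big(\|F^{b_k}\|^2+\E(\Delta_0a_k)^2+\pi(q_k)\Big)<\infty .
\end{equation}
For $s<t$ we have
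\[
a_k(X_s)-a_k(X_t)=\sum_{i=s}^{t-1}(a_k-Pa_k)(X_i)
-\sum_{i=s}^{t-1}\big(a_k(X_{i+1})-Pa_k(X_i)\big).
\]
Insert (\ref{ak}) and apply (\ref{fb}), Markov's inequality and Doob's
inequality to the three resulting sums. It follows that the probability of
\[
\big\{a_k(X_s)-a_k(X_t)\ge1\ \text{ for some }0\le s<t\le2^{k+1}\big\}
\]
is at most $C$ times the $k$th term of (\ref{summable}). So a.s.\ only finitely
many of these events occur.

Choose $L$ with $\pi(\Phi\le L)>0$. By Birkhoff's theorem, a.s.\ for all large
$k$ there is $t\in(2^k,2^{k+1}]$ with $\Phi(X_t)\le L\le h_k$, so that
$a_k(X_t)=0$. Consequently, for large $k$ and all $s\le2^k$, we have
$a_k(X_s)<1$ and hence $\Phi(X_s)<2\eta2^{k/2}$. Since $\eta$ is arbitrary, the
proof is complete.
\end{proof}

For $j\ge0$, define the resolvents $u_j$ and the tails $N_j$ of their square
function by
\begin{equation}\label{resolvent}
(2^{-j}+I-P)u_j=f,\qquad N_j=\sum_{k\ge j}2^{-k}u_k^2 .
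\end{equation}

\begin{lemma}\label{lem:res}
Under (A.1) and (A.2),
\[
\max_{t\le2^j}N_j(X_t)\to0\qquad\text{a.s.}
\]
Moreover, there is $W\ge0$ such that $|u_j|\le2^{j/2}+W$ for all $j$,
$\E(\Delta_0W)^2<\infty$, and $W(X_t)=o(\sqrt t)$ a.s.
\end{lemma}

\begin{proof}
With $\lambda=2^{-j}$ we have
$u_j=\lambda\sum_{m\ge1}(1+\lambda)^{-m-1}V_mf$, and the weights sum to at most
$1$. Since $1+\lambda\ge2^\lambda$, Jensen's inequality gives
\begin{equation}\label{sqsum}
\sum_j2^{-j}\|u_j\|^2\le\sum_m\|V_mf\|^2\sum_j4^{-j}2^{-m2^{-j}}
\le C\sum_m\frac{\|V_mf\|^2}{m^2}<\infty .
\end{equation}
In particular $2^{-j/2}u_j\to0$ a.e. So for $\eta>0$ the functions
\[
\Phi_J=\max_{j\le J}\big(u_j-\eta2^{j/2}\big)_+
\]
increase to an a.e.\ finite limit $\Phi^+_\eta$. If $\Phi_J(y)>0$ and the
maximum is attained at $j$, then $u_j(y)>0$, and (\ref{resolvent}) yields
\[
\Phi_J(y)\le f(y)+Pu_j(y)-\eta2^{j/2}\le f(y)+P\Phi_J(y).
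\]
Thus Lemma~\ref{lem:drift} applies to $\Phi_\eta^+$. It also applies to the
function $\Phi_\eta^-$ built in the same way from $-f$. We have
$|u_j|\le\eta2^{j/2}+\Phi^+_\eta+\Phi^-_\eta$. Therefore
$W=\Phi_1^++\Phi_1^-$ has the required properties, and letting $\eta\to0$ shows
that
\begin{equation}\label{usmall}
2^{-j}\max_{t\le2^j}u_j(X_t)^2\to0\qquad\text{a.s.}
\end{equation}

Now let $v_k=u_{k+1}-u_k$ and $e_k=2^{-k}(\|u_k\|^2+\|u_{k+1}\|^2)$. Then
$(I-P)v_k=2^{-k}u_k-2^{-k-1}u_{k+1}$, and so
\[
\|v_k\|^2\le2^{k+1}e_k,\qquad\|(I-P)v_k\|^2\le2^{1-k}e_k,\qquad
\En(v_k)\le2e_k .
\]
The process $v_k(X_t)-v_k(X_0)+\sum_{s<t}(I-P)v_k(X_s)$ is a martingale whose
increments have variance at most $2\En(v_k)$. Hence
$\E\max_{t\le2^k}v_k(X_t)^2\le C2^ke_k$. By (\ref{sqsum}),
\begin{equation}\label{vsum}
\sum_k2^{-k}\max_{t\le2^k}v_k(X_t)^2<\infty\qquad\text{a.s.}
\end{equation}
Finally, $u_k=u_j+\sum_{j\le i<k}v_i$ for $k\ge j$, so Young's convolution
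inequality gives
\[
N_j\le C\Big(2^{-j}u_j^2+\sum_{i\ge j}2^{-i}v_i^2\Big).
\]
The first claim follows from (\ref{usmall}) and (\ref{vsum}).
\end{proof}

\section{A Quenched Maximal Bound}\label{sec:max}

The result of this section needs no assumption on the chain beyond ergodicity.

\begin{thm}[Maximal Bound]\label{thm:max}
Assume (A.1) and (A.2). Then for $\pi$-a.e.\ $x$ and every $r>0$,
\begin{equation}\label{maxbound}
\limsup_{n\to\infty}\Pb_x\Big(\max_{t\le n}|S_t|>r\sqrt n\Big)
\le\frac{4\|f\|_{-1}^2}{r^2}.
\end{equation}
\end{thm}

\begin{remark}
The sum of the series (\ref{square}) does not appear in (\ref{maxbound}). Only
its finiteness is used. This makes the bound suitable for approximation in
$H_{-1}$.
\end{remark}

\begin{remark}
In Monte Carlo terms, let $f=g-\pi(g)$. From almost every starting point, and
without burn-in, the interval
$n^{-1}\sum_{t<n}g(X_t)\pm2\|f\|_{-1}/\sqrt{\alpha n}$ covers $\pi(g)$ with
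asymptotic probability at least $1-\alpha$.
\end{remark}

In the next lemma and in the proofs that use it, we write $n=2^j$ and $u=u_j$,
and all limits are taken as $j\to\infty$.

\begin{lemma}\label{lem:stop}
Assume (A.1) and (A.2). For a.e.\ $x$ there are stopping times
$\tau=\tau_j\le n$ with the following properties, where
$\bar u=\max_{t\le\tau}|u(X_t)|$ and $U=\E_x\sum_{s<\tau}(\Delta_su)^2$.
\begin{itemize}
\item[(a)] $\Pb_x(\tau<n)\to0$ and $\E_x\bar u^2=o(n)$.
\item[(b)] For every flow $G$ and a.e.\ $x$,
\[
\E_x\max_{m\le\tau}\Big|\sum_{s<m}\big(u\dv G+\Lambda(u,G)\big)(X_s)\Big|=o(n).
\]
\item[(c)] $\limsup U/n\le2\|f\|_{-1}^2$.
\item[(d)] For every $g\in H_{-1}$ and a.e.\ $x$,
\[
\limsup\frac1n\E_x\max_{m\le\tau}\Big|\sum_{s<m}(ug)(X_s)\Big|
\le\|f\|_{-1}\|g\|_{-1}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $K_j=N_j+2^{-j}W^2$. By Lemma~\ref{lem:res}, for a.e.\ $x$ we have
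$\max_{t\le n}K_j(X_t)\to0$ $\Pb_x$-a.s. Choose numbers
$\delta_j=\delta_j(x)\in(0,1]$ tending to $0$ so slowly that the events
$A_j=\{\max_{t\le n}K_j(X_t)>\delta_j\}$ satisfy $\Pb_x(A_j)\to0$. Put
\[
\tau=n\wedge\min\{t\ge0:K_j(X_t)>\delta_j\}.
\]
Then $\{\tau<n\}\subset A_j$, and $\tau\ge1$ for large $j$. We have
$u(X_t)^2\le\delta_jn$ for $t<\tau$, and outside $A_j$ also for $t=\tau$. On
$A_j$,
\[
|u(X_\tau)|\le\sqrt n+W(X_{\tau-1})+|\Delta_{\tau-1}W|
\le2\sqrt n+\max_{s<n}|\Delta_sW| .
\]
Hence, by (\ref{hopf}),
\[
\E_x\bar u^2\le\delta_jn+8n\Pb_x(A_j)+2\E_x\max_{s<n}(\Delta_sW)^2=o(n).
\]

(b) Let $a_j=u_j\mathbf1\{N_j\le1\}$. These functions do not depend on $x$.
Since $N_j$ is nonincreasing in $j$,
\begin{equation}\label{carleson}
\sum_j2^{-j}a_j^2\le1\qquad\text{everywhere.}
\end{equation}
Indeed, the sum equals $N_i$ for the first $i$ with $N_i\le1$, or zero if there
is no such $i$. This is the classical way of stopping a square function. By
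(\ref{fb}) and (\ref{carleson}),
\[
\sum_j4^{-j}\,\E\max_{m\le2^j}\Big(\sum_{s<m}\dv G^{a_j}(X_s)\Big)^2
\le C\sum_j2^{-j}\|G^{a_j}\|^2\le C\|G\|^2 .
\]
So the same series with $\E_x$ in place of $\E$ converges for a.e.\ $x$, and
therefore
\begin{equation}\label{divsmall}
\E_x\max_{m\le n}\Big|\sum_{s<m}\dv G^{a_j}(X_s)\Big|=o(n).
\end{equation}
For $s<\tau$ we have $u(X_s)=a_j(X_s)$, and (\ref{product}) gives
\[
\big(u\dv G+\Lambda(u,G)\big)(X_s)
=\dv G^{a_j}(X_s)+\E_{X_s}\big[(u-a_j)(X_1)G_0\big].
\]
By the Markov property, the total contribution of the last term is at most
\[
\E_x\sum_{s<\tau}|(u-a_j)(X_{s+1})|\,|G_s|
\le\E_x\Big(\bar u\max_{s<n}|G_s|\Big),
\]
because only $s=\tau-1$ can give a nonzero summand. This is $o(n)$ by (a),
(\ref{hopf}) and the Cauchy--Schwarz inequality. Together with
(\ref{divsmall}) this proves (b).

(c) and (d). For a.e.\ $x$ we have $U<\infty$, since $P^su^2(x)<\infty$ for all
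$s$. By the Markov property,
\[
\E_x\sum_{s<\tau}|\Lambda(u,G)(X_s)|\le\E_x\sum_{s<\tau}|G_s\Delta_su|
\le\sqrt U\Big(\E_x\sum_{s<n}G_s^2\Big)^{1/2}.
\]
Thus (b) and (\ref{hopf}) imply
\begin{equation}\label{pairing}
\E_x\max_{m\le\tau}\Big|\sum_{s<m}(u\dv G)(X_s)\Big|
\le o(n)+\sqrt{nU}\,\big(\|G\|+o(1)\big).
\end{equation}
Now sum the identity $\Delta_s(u^2)=(\Delta_su)^2+2u(X_s)\Delta_su$ over
$s<\tau$ and take expectations. Since $Pu-u=u/n-f$, we obtain
\[
U=\E_xu(X_\tau)^2-u(x)^2+2\E_x\sum_{s<\tau}\big(uf-u^2/n\big)(X_s).
\]
Apply (a), and (\ref{pairing}) with $f=\dv F$, to get
\[
U/n\le o(1)+2\sqrt{U/n}\,\big(\|F\|+o(1)\big).
\]
Hence $\limsup U/n\le4\|F\|^2\le2\|f\|_{-1}^2$, which is (c). For (d), write
$g=\dv G$ with $\|G\|^2\le\frac12\|g\|_{-1}^2$ and insert (c) in
(\ref{pairing}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:max}]
Let $d_s=u(X_{s+1})-Pu(X_s)$ and $M_t=\sum_{s<t}d_s$. By (\ref{resolvent}),
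\[
S_t=M_t+u(X_0)-u(X_t)+\frac1n\sum_{s<t}u(X_s),
\]
and so
\begin{equation}\label{SM}
\max_{t\le\tau}|S_t-M_t|\le3\bar u .
\end{equation}
The martingale difference $d_s$ is $\Delta_su$ minus its conditional mean. Hence
$\E_xM_\tau^2=\E_x\sum_{s<\tau}d_s^2\le U$. Kolmogorov's inequality,
(\ref{SM}) and parts (a) and (c) of Lemma~\ref{lem:stop} give, for all $r>0$,
\[
\limsup_{j\to\infty}\Pb_x\Big(\max_{t\le2^j}|S_t|>r2^{j/2}\Big)
\le\frac{2\|f\|_{-1}^2}{r^2}.
\]
For $2^{j-1}<n\le2^j$, apply this with $r/\sqrt2$ in place of $r$.
\end{proof}

\section{The Invariance Principle}\label{sec:ip}

Let $B_n(t)=n^{-1/2}S_{\lfloor nt\rfloor}$ for $t\in[0,1]$, and let $B$ be a
standard Brownian motion.

\begin{thm}[Quenched Invariance Principle]\label{thm:ip}
Under Assumption \ref{ass} the limit $\sigma^2=\lim n^{-1}\E S_n^2$ exists, and
for $\pi$-a.e.\ $x$ the process $B_n$ converges weakly under $\Pb_x$ to
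$\sigma B$ in $D[0,1]$.
\end{thm}

We single out two cases in which (A.3) holds automatically.

\begin{cor}[Normal Operators]\label{cor:normal}
Let $PP^*=P^*P$, and let $\mu_f$ be the spectral measure of $f$. If
$f\in H_{-1}$, that is, if
\begin{equation}\label{normal}
\int\frac{\mu_f(dz)}{1-\operatorname{Re}z}<\infty,
\end{equation}
then the conclusion of Theorem \ref{thm:ip} holds with
$\sigma^2=\int(1-|z|^2)|1-z|^{-2}\mu_f(dz)$.
\end{cor}

\begin{cor}[Reversed Martingales]\label{cor:rev}
If $f\in L^2$, $P^*f=0$ and (\ref{square}) holds, then the conclusion of Theorem
\ref{thm:ip} holds with $\sigma^2=\|f\|^2$.
\end{cor}

\begin{remark}
Corollary~\ref{cor:normal} applies to every ergodic random walk on a compact
metrizable abelian group, whether or not its step distribution $\nu$ is
symmetric. For a centred $f$, condition (\ref{normal}) then reads
\[
\sum_{\gamma\ne1}\frac{|\hat f(\gamma)|^2}{1-\operatorname{Re}\hat\nu(\gamma)}
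<\infty .
\]
The spectrum may approach $1$ tangentially. By \cite{DL}, one cannot replace
$1-\operatorname{Re}z$ by $|1-z|$ in (\ref{normal}). In the special case $P=P^*$
the two expressions coincide, and the corollary gives the statement asked for in
\cite{KV}.
\end{remark}

\begin{remark}
Under $\Pb$, the case $Q=P^*$ of Theorem~\ref{thm:ip} follows from the case
$Q=P$ by time reversal. Under $\Pb_x$ this symmetry is lost. For instance, the
condition $P^*f=0$ holds for the centred first binary digit under the doubling
map, and there $S_n$ is a function of $X_0$.
\end{remark}

We use the martingale invariance principle in the following form
\cite[Theorem 7.1.4]{EK}. Let $(\xi_{n,s})_{s<n}$ be a martingale difference
array such that $\E\max_s|\xi_{n,s}|\to0$ and
$\sum_{s<\lfloor nt\rfloor}\xi_{n,s}^2\to\sigma^2t$ in probability for each $t$.
Then the partial sum process converges weakly to $\sigma B$.

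\begin{proof}[Proof of Theorem \ref{thm:ip}]
Let $f_k=(I-Q)g_k$. The partial sums of $f_k$ differ by a coboundary from a
martingale with stationary increments, which runs in reversed time if $Q=P^*$.
Their asymptotic variance is therefore
\[
\sigma_k^2=\|g_k\|^2-\|Qg_k\|^2=2\En(g_k)-\|f_k\|^2 .
\]
By Lemma~\ref{lem:flow}, the sum of $n$ terms of $f-f_k$ has $L^2(\Pb)$ norm at
most $C\sqrt n\|f-f_k\|_{-1}$. So $\sigma^2$ exists and equals
$\lim\sigma_k^2$. From $\En(g_k)=\langle f_k,g_k\rangle$ we get
$\En(g_k)\le\|f_k\|_{-1}^2$, which is bounded in $k$. Hence
$\langle f-f_k,g_k\rangle\to0$, and
\begin{equation}\label{sigma}
2\langle f,g_k\rangle-\|f\|^2\to\sigma^2 .
\end{equation}
Below we discard countably many null sets of starting points.

\emph{The case $Q=P$.} The quenched invariance principle for $f_k$, with
variance $\sigma_k^2$, is classical. The martingale with increments
$g_k(X_{s+1})-Pg_k(X_s)$ satisfies the above conditions under $\Pb_x$ by
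(\ref{hopf}) and Birkhoff's theorem, and $g_k(X_t)=o(\sqrt t)$ a.s. Since
$\|V_nf_k\|\le2\|g_k\|$, the function $f-f_k$ satisfies (A.1) and (A.2). By
Theorem~\ref{thm:max}, for every $r>0$,
\[
\lim_{k\to\infty}\limsup_{n\to\infty}
\Pb_x\Big(\max_{t\le n}\Big|\sum_{s<t}(f-f_k)(X_s)\Big|>r\sqrt n\Big)=0 .
\]
The claim follows from \cite[Theorem 3.2]{Bil}.

\emph{The case $Q=P^*$.} Here $f_k$ need not satisfy (A.2), so we compute the
quadratic variation of $M$ directly. Take $n=2^j$. For two processes indexed by
$m$, write $\approx$ if the maximum over $m\le\tau$ of their absolute
difference has $\E_x$-expectation $o(n)$.

Put $\varphi=u-Pu=f-u/n$. For $s<\tau$, both $|Pu(X_s)|$ and $|d_s|$ are at most
$3\bar u+\max_{s<n}|f(X_s)|$. By Lemma~\ref{lem:stop}(a) and (\ref{hopf}),
\begin{equation}\label{jumps}
\E_x\max_{s<\tau}\big(Pu(X_s)^2+d_s^2\big)=o(n).
\end{equation}
Squaring $u(X_{s+1})=Pu(X_s)+d_s$ gives
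\[
d_s^2=\Delta_s(u^2)-2Pu(X_s)\,d_s+(2u\varphi-\varphi^2)(X_s).
\]
The first terms telescope to a sum that is $\approx0$. By the
Burkholder--Davis--Gundy inequality in $L^1$, (\ref{jumps}) and
Lemma~\ref{lem:stop}(c),
\[
\E_x\max_{m\le\tau}\Big|\sum_{s<m}Pu(X_s)d_s\Big|
\le C\Big(\E_x\max_{s<\tau}Pu(X_s)^2\Big)^{1/2}\sqrt U=o(n).
\]
Replacing $\varphi$ by $f$ changes the sum of the third terms by at most
$3\bar u^2+2\bar u\max_{s<n}|f(X_s)|$. Thus
\begin{equation}\label{QV}
\sum_{s<m}d_s^2\approx\sum_{s<m}(2uf-f^2)(X_s).
\end{equation}

The flow $G(y,z)=g_k(y)$ has $\dv G=f_k$ and $\Lambda(u,G)=-g_k\varphi$. So
Lemma~\ref{lem:stop}(b) gives
\[
\sum_{s<m}(uf_k)(X_s)\approx\sum_{s<m}(g_k\varphi)(X_s)
\approx\sum_{s<m}(g_kf)(X_s),
\]
where the error in the last step is at most $\bar u\max_{s<n}|g_k(X_s)|$.
Combine this with (\ref{QV}) and with Lemma~\ref{lem:stop}(d) for $g=f-f_k$ to
obtain
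\[
\limsup_{j\to\infty}\frac1n\E_x\max_{m\le\tau}
\Big|\sum_{s<m}\big(d_s^2-(2g_kf-f^2)(X_s)\big)\Big|
\le2\|f\|_{-1}\|f-f_k\|_{-1}.
\]
Apply Birkhoff's theorem to $2g_kf-f^2\in L^1(\pi)$, recall that
$\Pb_x(\tau<n)\to0$, and let $k\to\infty$ using (\ref{sigma}). We find that
\[
\frac1n\sum_{s<\lfloor nt\rfloor\wedge\tau}d_s^2\to\sigma^2t
\qquad\text{in }\Pb_x\text{-probability.}
\]
In view of (\ref{jumps}), the martingale invariance principle applies to
$\xi_{n,s}=n^{-1/2}d_s\mathbf1\{s<\tau\}$. By (\ref{SM}), $B_{2^j}$ converges
weakly to $\sigma B$.

Finally, for $2^{j-1}<n\le2^j$ and $\rho_n=n2^{-j}$ we have
$B_n(t)=\rho_n^{-1/2}B_{2^j}(\rho_nt)$. Along any subsequence on which $\rho_n$
converges, the limit is again $\sigma B$ by Brownian scaling. This completes
the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:normal}]
The form $\En$ is generated by $I-\frac12(P+P^*)$, so the integral in
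(\ref{normal}) equals $\|f\|_{-1}^2$. Condition (A.2) follows from
\[
\sum_{n\ge1}\frac1{n^2}\Big|\sum_{t<n}z^t\Big|^2
\le\sum_{n\ge1}\min\Big\{1,\frac4{n^2|1-z|^2}\Big\}
\le\frac C{|1-z|}\le\frac C{1-\operatorname{Re}z}.
\]
Let $g_k=\chi_k(P)f$, where $\chi_k(z)=(1-z)^{-1}\mathbf1\{|1-z|>1/k\}$. This is
a real function in $L^2$, and $\|f-(I-P)g_k\|_{-1}\to0$ by dominated
convergence. The formula for $\sigma^2$ is the limit of
$\|g_k\|^2-\|Pg_k\|^2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:rev}]
We have $f=(I-P^*)f$, which gives (A.1), (A.3) and $\sigma^2=\|f\|^2$.
\end{proof}

\section{An Example -- A Random Walk with Advance Notice}\label{sec:ex}

We now show that (\ref{square}) is the exact threshold in Theorems
\ref{thm:max} and \ref{thm:ip}, even if the summands are independent and
Gaussian under $\Pb$.

\begin{thm}\label{thm:sharp}
Let $\varepsilon(n)$ be nonincreasing, with $\varepsilon(1)=1$ and
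$\sqrt n\,\varepsilon(n)$ nondecreasing. Suppose that
$\sum_n\varepsilon(n)/n=\infty$. Then there are an ergodic Markov chain and a
function $f$ such that
\begin{itemize}
\item[(a)] the variables $f(X_t)$ are i.i.d.\ $N(0,1)$ under $\Pb$, and
$P^*f=0$, so that (A.1) and (A.3) hold;
\item[(b)] $\|V_nf\|^2\le3n\,\varepsilon(n)$ for all $n$;
\item[(c)] for $\pi$-a.e.\ $x$, the sequence $S_n/\sqrt n$ is not tight under
$\Pb_x$.
\end{itemize}
\end{thm}

One may take $\varepsilon(n)=(1+\frac12\log n)^{-1}$. Thus, under (A.1) and
(A.3), the bound $\|V_nf\|=O(\sqrt n/\log^\beta n)$ implies the quenched
invariance principle if and only if $\beta>1/2$.

\begin{proof}
Let $(Z_t)_{t\in\mathbb Z}$ be a random walk with $Z_0=0$ and i.i.d.\ $N(0,1)$
increments $Y_t=Z_{t+1}-Z_t$. Independently, let $(L_b)_{b\in\mathbb Z}$ be
i.i.d.\ positive integers with $\Pb(L_b\ge m)=\varepsilon(m)/m$. We think of the
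position at time $b$ as being announced $L_b$ steps in advance. Put
\[
X_t=\Big(L_{t+m},\ (Z_{t+m}-Z_t)\mathbf1\{L_{t+m}\ge m\}\Big)_{m\ge1}.
\]
Since $L_{t+1}\ge1$, there is a function $f$ with $f(X_t)=Y_t$.

The process $(X_t)$ is a factor of an i.i.d.\ sequence, so it is stationary and
ergodic. To check the Markov property, let
\[
\mathcal G_t=\sigma(L_b,\ b\le t;\ Y_s,\ s<t).
\]
The pair $(X_t,X_{t+1})$ is independent of $\mathcal G_t$. Every $X_s$ with
$s\le t$ is measurable with respect to $\mathcal G_t\vee\sigma(X_t)$, because
$b>t$ and $L_b\ge b-s$ imply $L_b\ge b-t$. Hence the conditional law of
$X_{t+1}$ given the past depends only on $X_t$. As $Y_t$ is independent of
$X_{t+1}$, we have $P^*f=0$. This proves (a).

Let $T=\{b\ge1:L_b\ge b\}$. The events $\{b\in T\}$ are independent and have
probabilities $\varepsilon(b)/b$. So $T$ contains $1$ and is a.s.\ infinite.
Given $X_0$, the walk is pinned at the times in $T$. Let $b_-$ be the largest
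element of $T$ not exceeding $n$, and let $b_+$ be the next element. Then
\[
V_nf(X_0)=\E(Z_n\mid X_0)=Z_{b_-}+\frac{n-b_-}{b_+-b_-}\,(Z_{b_+}-Z_{b_-}).
\]
Given $T$, the second moment of this variable is
\[
b_-+\frac{(n-b_-)^2}{b_+-b_-}\le b_-+\frac{n^2}{b_+}.
\]
Therefore
\[
\|V_nf\|^2\le\sum_{b\le n}\varepsilon(b)+n^2\sum_{b>n}\frac{\varepsilon(b)}{b^2}
\le2n\,\varepsilon(n)+n\,\varepsilon(n),
\]
which is (b).

Given $T$, each $Z_b/\sqrt b$ with $b\in T$ is $N(0,1)$. By Fatou's lemma, for
every $r$ the event $\{\limsup_{b\in T}|Z_b|/\sqrt b\ge r\}$ has positive
conditional probability. It is a tail event of $(Y_t)_{t\ge0}$, so this
probability is $1$. Thus $\limsup_{b\in T}|Z_b|/\sqrt b=\infty$ a.s. For
$b\in T$ the sum $S_b=Z_b$ is a function of $X_0$, and hence a constant under
$\Pb_x$. This proves (c).
\end{proof}

\section{Concluding Remarks}

For functions satisfying (A.1) and (A.3), the dyadic sequence
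$2^{-j/2}\|V_{2^j}f\|$ need only be square summable for the invariance principle
to hold from almost every point, whereas (\ref{MW}) asks it to be summable. The
passage from the stationary to the quenched statement uses no symmetry of $P$.
Theorem~\ref{thm:ip} complements \cite{CM} and does not contain it, because
(\ref{MW}) does not imply (A.1).

The example of Section~\ref{sec:ex} satisfies (A.3) with $Q=P^*$. We have not
determined whether (A.2) can be weakened for the subclass with $Q=P$. Our bounds
are asymptotic, and we give no estimate of how large $n$ must be for a given
starting point.

\end{document}
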